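\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Q}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pf}{\textit{Proof:} }
\newcommand{\eop}{\hfill $\Box$ \medskip}

\begin{document}

\title{\textbf{Brave new Shimura varieties:\\ topological automorphic forms\\ for symplectic, unitary and orthogonal groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
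\maketitle

\begin{abstract}
Consider a Shimura variety of Hodge type whose derived group is simply connected, at a prime $p$ of hyperspecial level where the group is split. We construct a one-dimensional formal group on an open part of it. We show that this is the formal group of a sheaf of commutative $S$-algebras as soon as $p\geq n+2$, where $n$ is the largest height that occurs. For Siegel varieties of any genus, $p\geq 5$ is enough. The same holds for orthogonal Shimura varieties of any dimension, although their heights are unbounded. The proof rests on a rigidity theorem, which identifies a class of commutative $S$-algebras with an ordinary category of algebraic data, and on a vanishing theorem for $\Ext$ groups over rings of power operations.
\end{abstract}

\medskip

\textsf{MSC-class:} 55P43; 55N34; 14G35; 14L05; 14A20.

\tableofcontents

\section{Introduction}

In the last section of \cite{TV}, To\"en and Vezzosi observe that topological modular forms turn the moduli stack of elliptic curves into a geometric $\mathbf{S}$-stack. They propose this example as the beginning of a geometry of abelian varieties and formal groups over the sphere spectrum. The main source of further examples has been Lurie's theorem \cite{Lu}, which realizes a moduli space whose deformation theory is that of a \emph{one-dimensional} $p$-divisible group. Among Shimura varieties, this covers curves \cite{HL} and the unitary varieties of signature $(1,n-1)$ \cite{BL}. It does not apply to the moduli of abelian varieties of dimension $g\geq 2$, or to orthogonal Shimura varieties of higher dimension. The latter include the moduli of K3 surfaces. There Szymik has constructed ring spectra up to homotopy at points of finite height \cite{Sz1}, and commutative $S$-algebras at ordinary points \cite{Sz2}.

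The aim of this paper is to remove the restriction to signature $(1,n-1)$. Let $\cS$ be the integral model over $\Z_p$ of a Shimura variety as in the abstract, with group $G$ and cocharacter $\mu$. We define an open subscheme $\cS^{\mathrm{fin}}$, containing the generic fibre and the ordinary locus, and a one-dimensional formal group $H$ on it. In general $H$ is not a summand of the formal group of the universal abelian scheme. Its heights can be read off from the Dynkin diagram: a height $h\geq2$ occurs exactly when there is a subdiagram of type $A_{h-1}$ with a node of $\mu$ at one end. Let $n$ be the largest height.

Our main result (Theorem \ref{main}) is that \emph{$H$ is the formal group of a sheaf of even periodic commutative $S$-algebras on $\cS^{\mathrm{fin}}$ if $p\geq n+2$, and also, for every $n$, if $G$ is a spinor group and $p\geq 5$.} The homotopy sheaves are automorphic line bundles, and the power operations are given by Hecke correspondences. For the classical families this reads as follows.
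\begin{center}
\begin{tabular}{lll}
group & largest height & primes\\ \hline
$GSp_{2g}$ & $2$ & $p\geq 5$\\
$GU(a,b)$, $ab\neq0$ & $\max(a,b)+1$ & $p\geq \max(a,b)+3$\\
$GSpin(d,2)$, $d\geq 3$ & $\lfloor d/2\rfloor+1$ & $p\geq 5$
\end{tabular}
\end{center}
Each of these varieties therefore gives a geometric $\mathbf{S}$-stack in the sense of \cite{TV} (Corollary \ref{geom}).

The topological part of the proof does not mention Shimura varieties. The power operations of a commutative $S$-algebra $R$ allow one to divide a point of $\Spf\pi_0R$ by a finite subgroup of its formal group. We call such a rule an \emph{isogeny structure}, and we single out two conditions on its derivative, \emph{mild} and \emph{conformal}. Under either condition, with the corresponding bound on $p$, the algebra $R$ together with its Adams operations of finite order exists and is determined by the isogeny structure up to a contractible space of choices (Theorem \ref{rigid}). Gluing over a scheme of any dimension is then automatic.

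The use of Adams operations to make obstruction groups sparse is an old idea; see for instance \cite{Ps}. Sparseness alone would require $p$ to be large compared with both the height and the dimension. The main new ingredient is Theorem \ref{van}, which shows that the remaining groups vanish in \emph{all} degrees. We prove it by playing the chromatic resolution of \cite{MRW} against Rezk's Koszul resolution \cite{R2}.

The algebra of power operations that we use is due to Ando, Hopkins, Strickland and Rezk \cite{AHS,St1,St2,R1,R3}. The obstruction theory is a form of that of Goerss and Hopkins \cite{GH}. Rezk and Balderrama have combined it with Koszul resolutions, with applications at heights at most two \cite{R2,Ba}, and Lawson and Naumann have given a commutativity criterion in terms of power operations at height two \cite{LN}. The construction of $H$ is a variant of Katz's Newton--Hodge filtration \cite{Ka}.

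We do not treat the prime $2$, the prime $3$ beyond height one, or the points of infinite height. Nor do we give a modular interpretation of our sheaves; see Question \ref{q}.

\bigskip

\textbf{Notations.} The prime $p$ is odd, and $\F_p^\times\subset\Z_p^\times$ is the Teichm\"uller subgroup. A commutative $S$-algebra is an $E_\infty$-ring spectrum, and we use the language of $\infty$-categories. Even periodic means even and weakly periodic. Formal groups are commutative and one-dimensional. For a formal group $H$, we write $\omega$ for its module of invariant differentials, $v_h$ for its Hasse invariants, and $I_h=(p,v_1,\dots,v_{h-1})$. For a $p$-complete ring $A$, the $p$-completed module of absolute differentials is $\Omega_A$.

\section{Isogeny structures}

In this section we introduce the algebraic data which will later be realized by commutative $S$-algebras.

\subsection{Fracture cubes}

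Let $A$ be a noetherian $p$-complete ring, with closed subsets $V(p)=Z_1\supset\dots\supset Z_{n+1}=\emptyset$ of $\Spec A$ such that each stratum $Z_h-Z_{h+1}$ is affine. Let $\Phi_hA$ be the ring of functions on the formal completion along this stratum. It is noetherian and flat over $A$, and it inherits the stratification. For $\bi=\{i_1<\dots<i_k\}\subset\{1,\dots,n\}$ put $A_\bi=\Phi_{i_1}\cdots\Phi_{i_k}A$. These rings form a cube. Except in the next proof, $\bi$ is always non-empty.

\begin{lem}\label{cube}
For any finite $A$-module $N$, one has $N\simeq\mathrm{holim}_\bi\, N\otimes_AA_\bi$.
\end{lem}

\pf Let $C$ be the total fibre of the cube $\bi\mapsto A_\bi$. By flatness it is enough to show that $C=0$. We prove by descending induction on $h$ that $C\otimes^{\mathbb L}Q=0$ for every module $Q$ supported on $Z_h$. By d\'evissage and the induction hypothesis, we may take $Q$ to be a module over the reduced stratum $Z_h-Z_{h+1}$. Then $Q\otimes A_\bi\to Q\otimes A_{\bi\cup\{h\}}$ is bijective for $h\notin\bi$. Indeed, both sides vanish if $\bi$ has an element less than $h$, and otherwise $A_{\bi\cup\{h\}}=\Phi_hA_\bi$. This proves the claim. Hence $C/p=0$, and $C$ is $p$-complete. \eop

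\begin{df}
A ring $A$ with a formal group $H$ is \emph{versal} if the following conditions hold.
\begin{itemize}
\item $A$ is noetherian and $p$-complete, and the Frobenius of $A/p$ is finite.
\item At each point of $\Spec A/p$ the height $h$ of $H$ is finite, and $p,v_1,\dots,v_{h-1}$ is part of a regular system of parameters of $A$.
\end{itemize}
We then take $Z_h=V(I_h)$, and we say that $A$ is \emph{pure of height $h$} if $A=\Phi_hA$.
\end{df}

Since Frobenius is finite, the relative Frobenius of the flat map $A/p\to A_\bi/p$ is bijective. This map is therefore regular, so $A_\bi$ is again versal. Moreover $A\to A_\bi$ is formally \'etale on rings in which $p$ is nilpotent. The module $\Omega_A$ is finite projective, and $\Omega_{A_\bi}=A_\bi\otimes\Omega_A$.

\subsection{Quotients by finite subgroups}

Let $(A,H)$ be versal. The finite locally free subgroups of $H$ of order $p^r$ are classified by a formal scheme $\Spf O_r$. Locally, $O_r=O_r(A)$ is a quotient of the ring of power series in the coefficients of the equation of the subgroup. We write $s:A\to O_r$ for the structure map, and $O_{r_1,\dots,r_k}$ for the analogous ring of flags. If $A$ is pure, these rings are finite locally free over $A$ and \'etale over $A[1/p]$. In that case $\Spec O_r$ classifies the subgroups of the $p$-divisible group $H[p^\infty]$ over arbitrary $A$-algebras; see \cite{St1}.

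\begin{df}\label{iso}
An \emph{isogeny structure} on $(A,H)$ assigns to each ring map $x:A\to C$, with $p$ nilpotent in $C$, and each finite locally free subgroup $K\subset x^*H$, a ring map $x/K:A\to C$ and an isogeny $x^*H\to(x/K)^*H$ with kernel $K$. These are natural in $C$ and satisfy two conditions.
\begin{itemize}
\item The subgroup $0$ gives the identity. For $K\subset K'$ one has $x/K'=(x/K)/(K'/K)$, and the isogenies compose.
\item If $p=0$ in $C$ and $K$ is the kernel of Frobenius, then $x/K=x^p$ and the isogeny is the relative Frobenius.
\end{itemize}
A \emph{triple} is a versal pair with an isogeny structure. A morphism of triples is a ring map $u:A\to A'$ with an isomorphism $u^*H\simeq H'$, compatible with the isogeny structures.
\end{df}

The universal case consists of ring maps $t:A\to O_r$ and isogenies $f:s^*H\to t^*H$.

\begin{lem}\label{glue}
An isogeny structure on $A$ extends uniquely to each $A_\bi$. Every compatible family of isogeny structures on the $A_\bi$ comes from a unique one on $A$.
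\end{lem}

\pf Modulo a nilpotent ideal, a subgroup $K$ of order $p^r$ is the kernel of the $r$-th power of Frobenius, so that $x/K\equiv x^{p^r}$. The first assertion thus follows from formal \'etaleness. The ring $O_r$ and the ring of functions on $s^*H$ are inverse limits of finite $A$-modules whose formation commutes with base change. So $t$ and $f$ glue by Lemma \ref{cube}, and the axioms can be checked on the $A_\bi$. \eop

In the same way, a morphism from $A$ to a pure triple of height $h$ factors uniquely through $\Phi_hA$.

\subsection{Isogenies of degree $p$}\label{degp}

Let $A$ be pure of height $h$. Locally on $\Spf A$ we may choose a $p$-typical coordinate $x$, which also trivializes $\omega$. Write
$$[p](x)=x\,g(x^{p-1}),\qquad g(y)=\sum_{a\geq0} g_ay^a=p+y\,w(y).$$
Then $O_1=A[[y]]/(g)$, and the universal subgroup has equation $x^p=yx$. Modulo $p$ the series $[p](x)$ is a series in $x^p$, so $w$ is a series in $y^p$. Thus
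$$w\equiv g_1+y^pw_2\pmod p,\qquad w_2:=\sum_{a\geq p+1}g_ay^{a-p-1},$$
and $g_1$, $g_{p+1}$ represent $v_1$, $v_2$. In $O_1$ we have $p=-yw$.

\begin{lem}\label{O1}
\begin{enumerate}
\item The ring $O_1$ is regular, $O_1/p$ is reduced, and $p$ vanishes to order at most $2$ at each prime of $O_1$.
\item Suppose that $A$ is a triple and $1\leq j\leq h$. There is $z_j\in O_1$ with $y^jz_j\in t(I_j)O_1$, whose image in $O_1/(y,s(I_j))=A/I_j$ is a unit multiple of $v_j$.
\item For a triple, $y^2w_2\in t(I_2)O_1$.
\end{enumerate}
\end{lem}

\pf (1) The element $y$ is a non-zero-divisor in the Jacobson radical, and $O_1/y=A/p$ is regular. As $w\equiv v_1$ modulo $y$, the divisor of $w$ is regular or empty, and it has no component in common with that of $y$. Now use $p=-yw$.

(2) The series $f(x)$ is a unit multiple of $x^p-yx$. Let $b(x)=\sum b_ax^a$ be the isogeny with $b\circ f=[p]$ and $f\circ b=[p]$. Modulo $t(I_j)$ and $x^{p^j}$, the second equation gives $b^p=yb$. Hence $yb_1=0$, and $yb_{p^i}=b_{p^{i-1}}^p$ for $0<i<j$. By induction $y^{i+1}b_{p^i}=0$ modulo $t(I_j)$. Take $z_j=b_{p^{j-1}}$. The first equation, read modulo $(y,s(I_j))$, gives its image.

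(3) Compare the coefficients of $x^p$ in $f\circ[p]=[p]\circ f$ modulo $p$. This gives $yg_1=\epsilon y^pt(g_1)$ with $\epsilon$ a unit. Also $yg_1=-y^{p+1}w_2$ modulo $p$. So $y^p$ kills $yw_2+\epsilon t(g_1)$ in the reduced ring $O_1/p$, and therefore so does $y$. \eop

Let $A$ be a pure triple. As $O_r[1/p]$ is \'etale over $A[1/p]$, the map $t$ has a derivative
$$dt:t^*\Omega_A[1/p]\longrightarrow s^*\Omega_A[1/p].$$
The isogeny $f$ has a derivative $e:t^*\omega\to s^*\omega$, which for $r=1$ is locally a unit multiple of $y$. Put
$$W=\omega^{-1}\otimes\Omega_A,\qquad \phi_r=dt/e:\ t^*W[1/p]\longrightarrow s^*W[1/p].$$

\begin{df}\label{mild}
\begin{itemize}
\item A pure triple is \emph{mild} if $p\,s^*\Omega_A\subset dt(t^*\Omega_A)$ over $O_1$.
\item A pure triple is \emph{conformal} if $W$ has a perfect symmetric bilinear form for which $\phi_1$ is a similitude with multiplier in $O_1^\times$.
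\item A triple $A$ is \emph{rigid} if all the $A_\bi$ are mild and all heights are at most $p-2$, or if all the $A_\bi$ are conformal and $p\geq5$.
\end{itemize}
\end{df}

Locally, mildness says that $w\,s^*W\subset\phi_1(t^*W)$.

\begin{lem}\label{conf}
Let $A$ be conformal, choose a coordinate as above, and put $\ell=\sum_{a\geq1}y^{a-1}dg_a\in s^*W$. Then $\phi_1(t^*W)$ contains every $\xi\in s^*W$ with $(\xi,\ell)\in wO_1$. In particular $A$ is mild.
\end{lem}

\pf The derivative $w'(y)$ is divisible by $p=-yw$, so $g'=w+yw'$ is a unit multiple of $w$ in $O_1$. The relation $g'dy+y\ell=0$ shows that $dy$ is a unit multiple of $y\ell/w$. For $a\in A$, the Frobenius axiom gives $t(a)=a^p+yb$ with $b\in O_1$. Hence
$$dt(da)=pa^{p-1}da+y\,db+b\,dy\ \in\ y\,(s^*\Omega_A+O_1\,\ell/w).$$
The self-dual lattice $\phi_1(t^*W)$ is therefore contained in $s^*W+O_1\ell/w$. It must then contain the dual of this lattice. \eop

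\section{A vanishing theorem for power operations}

Throughout this section $A$ is a pure triple of height $h$.

\subsection{Isogeny modules}\label{kos}

An \emph{isogeny module} is an $A$-module $N$ with $O_r$-linear maps $\psi_N:t^*N\to s^*N$, for $r\geq 0$, compatible with identities and composition. These are the left modules over the graded ring
$$\Gamma=\Gamma_A=\bigoplus_r\Hom_A(O_r,A).$$
They have a tensor product over $A$, and $\omega$ is one of them, with $\psi_\omega=e$.

Rezk proves in \cite{R2} that over the Lubin--Tate ring $\Gamma$ is Koszul, and that its Koszul modules $C_r$ are finite projective and vanish for $r>h$. The same holds over $A$. Indeed, the graded pieces of the reduced bar complex are dual to complexes of rings of flags. These depend only on $H$ and commute with base change, and $H$ comes from the Lubin--Tate ring after a faithfully flat extension. We use two consequences.
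\begin{itemize}
\item The map $O_r\to O_{1,\dots,1}$ is a split injection of $A$-modules. This needs no isogeny structure.
\item If a $\Gamma$-module $M$ is finite projective over $A$, then $\mathbb R\Hom_\Gamma(M,N)$ is computed by a natural complex with terms $\Hom_A(C_r\otimes_AM,N)$, for $0\leq r\leq h$.
\end{itemize}

\begin{df}
A \emph{cotangent module} is a $\Gamma$-module $M$, finite projective over $A$, with a surjection $W\to M$ which, after inverting $p$, intertwines $\phi_r$ and $\psi_M$ for all $r$.
\end{df}

\begin{thm}\label{van}
Let $M$ be a cotangent module. Suppose that all the $A_\bi$ are mild and $m\geq h$, or that all the $A_\bi$ are conformal and $m\geq2$. Then
$$\mathbb R\Hom_\Gamma(M,\omega^m\otimes N)=0$$
for every $\Gamma$-module $N$ which is killed by $p$, or is $p$-complete and torsion-free.
\end{thm}

\subsection{Proof of the vanishing theorem}

We keep the hypotheses of the theorem and write $F(N)=\mathbb R\Hom_\Gamma(M,\omega^m\otimes N)$. Three lemmas are needed.

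\begin{lem}\label{hom}
If $pN=0$, then $H^0F(N)=0$.
\end{lem}

\pf Let $c:M\to\omega^m\otimes N$ be $\Gamma$-linear, with image $Q$. Over $O_1$ we have
$$s^*c\circ\psi_M=(e^m\otimes\psi_N)\circ t^*c.$$
We may work locally on $\Spf A$, with the notation of \S\ref{degp}. The equation shows:
\begin{equation}\label{star}
\text{if $I_jQ=0$ and $y^mz\in t(I_j)O_1$, then $z\cdot s^*c\circ\psi_M=0$.}
\end{equation}

Suppose that $I_jQ=0$ with $j\leq\min(m,h)$; this is true for $j=1$. Apply (\ref{star}) to the element $z_j$ of Lemma \ref{O1}. By mildness the image of $\psi_M$ contains $w\,s^*M$, so $z_jw$ kills $s^*Q$. Multiplication by $w$ is an injection $A/p=O_1/y\to O_1/p$. Its cokernel is free over $A/p$ by Weierstrass preparation, so it stays injective after tensoring with $Q$. Hence $v_jQ=0$, that is, $I_{j+1}Q=0$. If $m\geq h$, we reach the unit ideal and are done.

There remains the conformal case with $h\geq3$, where we now know that $I_2Q=0$. Apply (\ref{star}) to $w_2$, using Lemma \ref{O1}(3). As before, multiplication by $w_2$ embeds $Q[y]/y^{p+1}$ into
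$$s^*Q=Q\otimes (A/I_2)[[y]]/(y^{p+1}w_2).$$
So $s^*c\circ\psi_M$ vanishes modulo $y^{p+1}$. Use the bilinear form to view $W\to M\to Q$ as an element $\tilde c\in W\otimes Q$. By Lemma \ref{conf}, $\tilde c$ is orthogonal to $\ell^\perp$ modulo $y^{p+1}$.

Since $A$ is versal and $h\geq3$, the elements $dg_1$ and $dg_{p+1}$ are locally part of a basis of $W$. In particular $\ell$ is unimodular. It follows that $\tilde c$ is a multiple of $\ell$, so that $\ell\wedge\tilde c=0$ in $\Lambda^2W\otimes Q[y]/y^{p+1}$. But $\tilde c$ does not depend on $y$. The coefficients of $1$ and $y^p$ give $dg_1\wedge\tilde c=dg_{p+1}\wedge\tilde c=0$, and thus $\tilde c=0$. \eop

\begin{lem}\label{central}
There is an integer $a<m$ such that $p^aH^iF(N)\subset p^mH^iF(N)$ for all $i$ and all $N$.
\end{lem}

\pf Division by $H[p]$ is an endomorphism $\tau$ of the triple $A$, with $\tau^*H\simeq H$. It preserves $I_h$ and induces a power of Frobenius on the regular ring $A/I_h$, so it is flat. As $[p]$ commutes with all isogenies, it defines a natural transformation $\theta:\tau^*\to\mathrm{id}$ of exact functors on $\Gamma$-modules, and $\theta_\omega=p$. For $\xi\in H^iF(N)$, naturality gives
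$$\xi\circ\theta_M=p^m\,(1\otimes\theta_N)\circ\tau^*\xi .$$
It is therefore enough to find $a<m$ for which $p^a\theta_M^{-1}$ is integral. This map is then $\Gamma$-linear, and we compose the equation with it.

Over the finite flat cover of Drinfeld bases, $[p]$ is a composite of $h$ isogenies of degree $p$. Their derivatives $e_i$ have product $p$. In the mild case the cokernel of the $i$-th factor of $\theta_M$ is killed by $p/e_i$, so $a=h-1$ works. In the conformal case $d\tau/p$ is a similitude of $W$ with unit multiplier. As $d\tau$ is integral, so is its adjoint, which is a unit multiple of $p(d\tau/p)^{-1}$. So $a=1$ works. \eop

Let $j<h$ and $A'=\Phi_jA$. Isogenous $p$-divisible groups have the same \'etale rank, so $t$ extends by continuity to a map $A'\to A'\otimes_{A,s}O_r$. Hence $\Gamma'=A'\otimes_A\Gamma$ is a ring, and $A'\otimes_A-$ carries $\Gamma$-modules to $\Gamma'$-modules.

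\begin{lem}\label{change}
If Theorem \ref{van} holds in height $j$, then $F(N)=0$ for every $\Gamma'$-module $N$ killed by $p$.
\end{lem}

\pf Put $M'=A'\otimes M$. By flatness, $F(N)=\mathbb R\Hom_{\Gamma'}(M',\omega^m\otimes N)$. The ring $\Gamma'$ is dual to the schemes of subgroups of the $p$-divisible group $H[p^\infty]_{A'}$. Its subring $\Gamma_{A'}$ corresponds to the connected subgroups. Restricted to $\Gamma_{A'}$, the module $M'$ is a cotangent module.

The identity component of a subgroup is open and closed in it. So every isogeny factors uniquely as one with connected kernel followed by one with \'etale kernel. Let $O_r^{\text{\'et}}$ classify the \'etale subgroups, and let $\Gamma^{\text{\'et}}$ be the sum of the duals of these rings. The factorization says that $\Gamma'=\Gamma_{A'}\otimes_{A'}\Gamma^{\text{\'et}}$ as a left $\Gamma_{A'}$-module. Therefore coinduction
$$\mathcal I(N)=\Hom_{\Gamma_{A'}}(\Gamma',N)=\prod_rN\otimes_{A',s}O_r^{\text{\'et}}$$
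is exact. Since $e$ is invertible over $O_r^{\text{\'et}}$, the natural map $\omega^m\otimes\mathcal I(N)\to\mathcal I(\omega^m\otimes N)$ is bijective. Thus
$$F(\mathcal I(N))=\mathbb R\Hom_{\Gamma_{A'}}(M',\omega^m\otimes N)=0.$$
The map $N\to\mathcal I(N)$ is injective, so $H^iF(N)=H^{i-1}F(\mathcal I(N)/N)$. Induction on $i$, for all $N$ at once, finishes the proof. \eop

\textit{Proof of Theorem \ref{van}:} We use induction on $h$. By \S\ref{kos}, $F$ is computed by a complex in degrees $[0,h]$ whose terms are exact in $N$ and commute with sums. If $N$ is $p$-complete and torsion-free, then $F(N)$ is $p$-complete with reduction $F(N/p)$. A module killed by $p$ has a resolution by sums of copies of $\Gamma/p$. It is thus enough to treat $N^1=\Gamma/p$.

This module is flat over $A/p$, and the Hasse invariants form a regular sequence. So we have the chromatic exact sequences of $\Gamma$-modules
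$$0\longrightarrow N^j\longrightarrow \Phi_jA\otimes_AN^j\longrightarrow N^{j+1}\longrightarrow0,\qquad 1\leq j<h.$$
Here $N^j$ is supported on $Z_j$, and the middle term is $v_j^{-1}N^j$. Lemma \ref{change} gives $H^iF(N^1)=H^{i-h+1}F(N^h)$. By Lemma \ref{hom} this vanishes for $i<h$.

Let $\widehat\Gamma$ be the $p$-completion of $\Gamma$. The Bockstein sequence now shows that $H^iF(\widehat\Gamma)=0$ for $i<h$, and that $X=H^hF(\widehat\Gamma)$ has no $p$-torsion. Lemma \ref{central} then gives $X=pX$. Since $X$ is derived $p$-complete, $X=0$. Hence $F(\widehat\Gamma)=0$ and $F(N^1)=0$. \eop

\section{Brave new rigidity}

We now compare triples with commutative $S$-algebras.

\subsection{Adams algebras}\label{adams}

Fix a height $h$. Let $E$ be the Lubin--Tate theory of the Honda group over $\F_{p^h}$, let $\mathfrak m\subset E_0$ be the maximal ideal, and let $\mathbb G$ be the extended Morava stabilizer group. In this subsection and the next, smash products and $E$-homology are $K(h)$-localized. Pro-free means the completion of a free module. We recall three facts.

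\begin{itemize}
\item[(P1)] There is a monad $\mathbb T$ on $E_0$-modules with the following property. If $X$ is a $K(h)$-local $E$-module with even pro-free homotopy, then the free $K(h)$-local commutative $E$-algebra on $X$ is even, and its $\pi_0$ is the completion of $\mathbb T\pi_0X$. This is a completed polynomial ring \cite{St2,R1,BF}.

\item[(P2)] On a pro-free $E_0$-algebra, a $\mathbb T$-algebra structure is the same as an isogeny structure compatible with the tautological one on $E_0$. Morphisms correspond as well \cite[Theorems A and B]{R1}. The correspondence uses Strickland's isomorphism $O_r(E_0)\simeq E^0B\Sigma_{p^r}/(\text{transfers})$ \cite{St2}.

\item[(P3)] The abelian group objects over a $\mathbb T$-algebra $B$ are the square-zero extensions $B\oplus(\omega\otimes N)$, where $N$ is an isogeny module over $B$. The universal $\mathbb T$-derivation is $B\to\Omega_{B/E_0}$. See \cite{R3} and \cite[\S\S4, 6]{Ba}. The twist by $\omega$ expresses the isomorphism $\Delta\simeq\Gamma$ of \cite[\S3]{R2}.
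\end{itemize}

Let $(A,H)$ be pure of height $h$. It is Landweber exact, so it defines an even periodic homotopy ring spectrum $Y$, functorially up to homotopy \cite[\S2]{HSt}. This spectrum is $K(h)$-local. The ring $B=E_0Y$ is pro-free, and $\Spf B\to\Spf A$ is the pro-\'etale $\mathbb G$-torsor which classifies identifications of $H$ with a deformation of the Honda group. Such an identification passes to $H/K$. By Galois descent and (P2), isogeny structures on $A$ are therefore the same as $\mathbb G$-equivariant $\mathbb T$-algebra structures on the ring $B$. The same holds for morphisms.

In particular, if $R$ is an even periodic commutative $S$-algebra and $\pi_0R$ is pure, then $\pi_0R$ is a triple. The maps $t$ and $f$ are the total power operations of $R$ and of $R^{\mathbb{CP}^\infty}$, taken modulo transfers \cite{AHS}. Strickland's isomorphism sends the coefficients of the universal subgroup to the Chern classes of the permutation representation. So this structure is natural for all maps of such algebras, \emph{even between different heights}.

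If $A=\pi_0R$ is only versal, put $R_\bi=L_{K(i_1)}\cdots L_{K(i_k)}R$. This is even periodic with $\pi_0R_\bi=A_\bi$. By Lemma \ref{glue}, $\pi_0R$ is again a triple, functorially in $R$.

\begin{df}
An \emph{Adams algebra} is an even periodic commutative $S$-algebra $R$ with $\pi_0R$ versal, together with an action of $\F_p^\times$ in which $\zeta$ acts trivially on $\pi_0R$ and by $[\zeta]$ on the formal group. Morphisms are equivariant maps. We call $R$ \emph{rigid} if the triple $\pi_0R$ is rigid in the sense of Definition \ref{mild}.
\end{df}

\begin{thm}\label{rigid}
The functor $\pi_0$ is an equivalence from the $\infty$-category of rigid Adams algebras to the ordinary category of rigid triples.
\end{thm}

\subsection{The $K(h)$-local case}

Let $\F_p^\times$ act on $E$ through the centre of $\mathbb G$. Let $\cL$ be the $\infty$-category of $K(h)$-local spectra $Y$ with an action of $\F_p^\times$ and an equivariant unit $S\to Y$, such that:
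\begin{itemize}
\item[(a)] $E_*Y$ is even, and $E_0\to E_0Y$ is injective with pro-free cokernel;
\item[(b)] the diagonal action of $\F_p^\times$ on $E_0Y$ is trivial;
\item[(c)] the map of spectra $Y\to E\wedge Y$ has a retraction.
\end{itemize}

The spectrum $Y$ of a non-zero pure pair $(A,H)$ is an object of $\cL$. The homotopy action given by the $[\zeta]$ can be made coherent because $p-1$ is invertible. Conditions (a) and (b) follow from the description of $E_0Y$ above. For (c), note that $Y$ is a retract of $BP\wedge Y$, and that $L_{K(h)}BP$ is a retract of a $K(h)$-local sum of suspensions of $E$ \cite[Theorem 4.1]{HSa}.

Let $P$ be the monad which sends an equivariant $K(h)$-local spectrum with unit to the free $K(h)$-local commutative $S$-algebra on it, with the same unit.

\begin{lem}\label{L}
The monad $P$ preserves $\cL$. For $X,Y\in\cL$, the set $\pi_0\Map_\cL(X,Y)$ consists of the unital $\mathbb G$-equivariant linear maps $E_0X\to E_0Y$. For $k>0$, the group $\pi_k\Map_\cL(X,Y)$ is zero unless $2p-2$ divides $k$, in which case it is $\Hom_{E_0}(E_0X/E_0,E_kY)^{\mathbb G}$.
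\end{lem}

\pf Let $X'$ have even pro-free $E$-homology. The natural map
$$[\Sigma^kX',Y]\longrightarrow\Hom_{E_0}(E_0X',E_kY)^{\mathbb G}$$
is bijective when $Y$ is replaced by $E\wedge Y$, since $E_*(E\wedge Y)$ is the module of continuous maps $\mathbb G\to E_*Y$. By (c) it is bijective for $Y$. By (b), conjugation by $\zeta$ acts on this group by $\zeta^{k/2}$ when $k$ is even. Taking invariants for $X'=S$, $X$ and $X/S$ gives the assertions on mapping spaces.

For $PY$, condition (a) follows from (P1), because the unit of $E\wedge Y$ splits. The diagonal action on $E_0PY$ is $E_0$-linear, commutes with power operations and fixes the generators, which gives (b). By (c) for $Y$ there is a unital map $E\to Y\to PY$. Then $E\wedge PY\to PY\wedge PY\to PY$ is a retraction. \eop

By Lemma \ref{L} and \S\ref{adams}, the non-zero pure triples of height $h$ form a full subcategory of the $P$-algebras in the homotopy category $\mathbf{Ho}(\cL)$. For a morphism $Y\to Y'$ of such $P$-algebras, the bar resolution makes $\pi_k\Map_\cL(P^\bullet Y,Y')$ into a cosimplicial abelian group.

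\begin{lem}\label{obs}
If $Y\to Y'$ comes from a morphism $A\to A'$ of pure triples of height $h$, and $A$ is rigid, then this cosimplicial group is acyclic for every $k>0$.
\end{lem}

\pf We may assume that $k=2(m+1)$, where $p-1$ divides $m+1$. Put $B=B_{-1}=E_0Y$ and $B_i=E_0P^{i+1}Y$. An element of the $i$-th group is a lift of $P^{i+1}Y\to Y'$ to a map of $P$-algebras in $\mathbf{Ho}(\cL)$ with target $(Y')^{S^k}$. In other words, it is a $\mathbb G$-invariant $\mathbb T$-derivation $B_i\to E_kY'=\omega^{m+1}\otimes E_0Y'$. By (P3) our complex is that of equivariant maps of isogeny modules
$$L_\bullet\longrightarrow\omega^m\otimes E_0Y',\qquad L_i=\omega^{-1}\otimes B\,\widehat\otimes_{B_i}\,\widehat\Omega_{B_i/E_0}.$$
As $B_i$ is free on $B_{i-1}$, the module $L_i$ is the completed free isogeny module on $\omega^{-1}\otimes B\,\widehat\otimes\,(B_{i-1}/E_0)$.

Modulo each power of $\mathfrak m$, the map $B_\bullet\to B$ is a resolution by polynomial rings, so it computes the cotangent complex. Now $B$ is flat over $E_0$, and $B/\mathfrak m$ is ind-\'etale over $A/I_h$, which is regular with finite Frobenius. The cotangent complex is therefore finite projective and concentrated in degree zero. So $L_\bullet$ is a resolution of $\omega^{-1}\otimes\widehat\Omega_{B/E_0}$. The latter is a quotient of $B\otimes_AW$, on which $\psi$ is induced by $dt/e$. It descends along the $\mathbb G$-torsor to a cotangent module $M$ over $A$.

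The resolution descends too. Modulo each power of $I_h$ its terms are projective over $A$ modulo that power, because projectivity descends along faithfully flat maps. So it is split as a complex of $A$-modules, and its terms are completed induced $\Gamma$-modules. The completed bar resolution of $M$ has the same two properties, so the two are homotopy equivalent. Since $A'$ is complete, our complex computes $\mathbb R\Hom_\Gamma(M,\omega^m\otimes A')$. Finally $m\geq p-2$, so Theorem \ref{van} applies. \eop

\begin{lem}\label{pure}
The functor $\pi_0$ is an equivalence between the rigid Adams algebras and the rigid triples which are pure of height $h$.
\end{lem}

\pf We may disregard the zero ring. The space of algebra maps $R\to R'$ is $\mathrm{Tot}\,\Map_\cL(P^\bullet R,R')$. Its fibre over a morphism of triples is the totalization of a cosimplicial simply connected space. By Lemma \ref{obs} and the Postnikov tower, this fibre is contractible. So $\pi_0$ is fully faithful.

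Now let $Y$ be the $P$-algebra in $\mathbf{Ho}(\cL)$ defined by a rigid triple. We have to lift it to $\cL$. For a space with simply connected components, the Postnikov tower and its $k$-invariants are functorial and compatible with finite products. We may therefore apply them to the mapping spaces of $\cL$; see \cite{HNP}.

Let $\cL_k$ be obtained by $k$-truncating these spaces. Let $\mathcal K(k,i)$ be obtained by replacing each of their components $Z$ with $K(\pi_kZ,i)$. Then $\cL_1=\mathbf{Ho}(\cL)$ and $\cL=\lim\cL_k$, and
$$\cL_k=\cL_{k-1}\times_{\mathcal K(k,k+1)}\cL_1,\qquad \mathcal K(k,k+1)=\cL_1\times_{\mathcal K(k,k+2)}\cL_1 .$$
These constructions preserve products and fix ordinary categories. So the monad $P$ acts compatibly on all these $\infty$-categories.

For each such $\infty$-category $\mathcal C$, let $\mathcal M(\mathcal C)$ be the space of lifts of $Y$ to a $P$-algebra in $\mathcal C$. The functor $\mathcal M$ preserves limits, and $\mathcal M(\cL_1)$ is a point. Hence
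$$\mathcal M(\mathcal K(k,k+1))=\Omega\,\mathcal M(\mathcal K(k,k+2))=\mathrm{Tot}\,K(\pi_k\Map_\cL(P^\bullet Y,Y),k+2).$$
The second equality holds because a loop is an algebra endomorphism lying over the identity of $Y$. This space is contractible by Lemma \ref{obs}. By induction each $\mathcal M(\cL_k)$ is contractible, and so is $\mathcal M(\cL)$. \eop

\subsection{Gluing the heights}

\textit{Proof of Theorem \ref{rigid}:} Let $R$ and $R'$ be rigid Adams algebras, with triples $A$ and $A'$. Lemma \ref{cube}, applied to the homotopy groups, gives $R'\simeq\mathrm{holim}_\bi R'_\bi$. By Lemma \ref{pure},
\begin{align*}
\Map(R,R')&\simeq\mathrm{holim}_\bi\,\Map(L_{K(\min\bi)}R,R'_\bi)\\
&\simeq\lim\nolimits_\bi\Hom(\Phi_{\min\bi}A,A'_\bi)=\lim\nolimits_\bi\Hom(A,A'_\bi)=\Hom(A,A').
\end{align*}
So $\pi_0$ is fully faithful.

Let $A$ be a rigid triple. Each $A_\bi$ is in the essential image, so by full faithfulness the whole punctured cube lifts. Let $R$ be the homotopy limit of the lift. By Lemma \ref{cube}, $R$ is even periodic, with $\pi_0R=A$ and formal group $H$. Its isogeny structure agrees with the given one on each $A_\bi$, and hence on $A$. \eop

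\section{Shimura varieties and geometric $\mathbf{S}$-stacks}

In this last section we show that Shimura varieties give rigid triples.

\subsection{The setting}\label{setting}

Fix a Shimura datum of Hodge type whose group $G$ has simply connected derived group and is split over $\mathbb Q_p$. Fix a place of the reflex field above $p$; the completion there is $\mathbb Q_p$. The level is hyperspecial at $p$ and small enough away from $p$. We use the following properties of the integral canonical model $\cS$.

\begin{itemize}
\item[(S1)] $\cS$ is smooth over $\Z_p$. It is the normalization of the closure of its generic fibre in a Siegel moduli scheme with polarization of degree prime to $p$, and it is unramified over that scheme \cite{Ki1}. The Tate module of the universal abelian scheme $\mathcal A$, with its tensors, defines a $G(\Z_p)$-torsor on the generic fibre.

\item[(S2)] A representation of $G$ over $\Z_p$ gives a local system on the generic fibre, and a strongly divisible filtered $F$-crystal on the $p$-adic completion. These correspond under the crystalline comparison isomorphism, compatibly with tensor products. The Kodaira--Spencer map identifies the tangent bundle with $\mathfrak g/\mathfrak p$, where $\mathfrak p$ is the stabilizer of the Hodge filtration \cite{Ki1,Lo}.

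\item[(S3)] A point of $\cS(\overline\F_p)$ is determined by its image in the Siegel scheme and by its crystalline tensors. These correspond to the \'etale tensors of any lift \cite[\S1.3, Corollary 1.3.11]{Ki2}.
\end{itemize}

Let $\mu$ be the dominant Hodge--Tate cocharacter, with the convention that $\Z_p(1)$ has weight $1$. It is minuscule. A \emph{node of $\mu$} is a simple root $\alpha$ with $\langle\alpha,\mu\rangle=1$. Choose a weight $\varpi$ such that
$$\langle\varpi,\alpha^\vee\rangle=\langle\alpha,\mu\rangle\ \text{ for all simple roots }\alpha,\qquad\langle\varpi,\mu\rangle=1 .$$
The first condition can be met because the derived group is simply connected. The second is then met by twisting with the similitude character.

Let $V$ be the Weyl module of highest weight $\varpi$. Up to a character, it is the primitive part of $\Lambda^g$ for $GSp_{2g}$, it is $\Lambda^a$ for $GU(a,b)$, and it is the quadratic lattice for $GSpin(d,2)$. The $\mu$-weights of $V$ are at most $1$. The part $V^1$ of weight $1$ is the highest weight line, whose stabilizer is the standard parabolic $P_\mu$. For a root $\beta$ with $\langle\beta,\mu\rangle=1$, the number $\langle\varpi,\beta^\vee\rangle$ is $1$ or $2$. As $p$ is odd, the sum of these root spaces therefore maps isomorphically to $\Hom(V^0,V^1)$, where $V^0$ is the part of weight $0$.

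A \emph{chain of height $h$} is a sequence $J=(\alpha_1,\dots,\alpha_{h-1})$ of simple roots which forms, in this order, a diagram of type $A_{h-1}$, and in which $\alpha_1$ is a node of $\mu$. The empty chain has height $1$. Let $n$ be the largest height of a chain. Put
$$\mu_i=\mu-\alpha_1^\vee-\dots-\alpha_{i-1}^\vee,\qquad\varpi_i=\varpi-\alpha_1-\dots-\alpha_{i-1}\qquad(1\leq i\leq h).$$
Then $\langle\varpi_i,\mu_j\rangle=\delta_{ij}$. The homomorphism $SL_h\to G$ defined by $J$ extends to $\iota:GL_h\to G$, with $\iota(\mathrm{diag}(a_i))=\prod\mu_i(a_i)$. Through $\iota$, the sum $V_J\subset V$ of the weight spaces of the $\varpi_i$ is the standard representation. It is stable under the Borel subgroup.

\subsection{The formal group}

Let $\mathbb V$ be the local system of $V$, and let $\cV$ be the filtered $F$-crystal which corresponds to $\mathbb V(-1)$. Its Hodge degrees are non-negative, and $\gr^0\cV$ is a line bundle.

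\begin{lem}\label{newton}
Suppose that, at a geometric point of $\cS_{\F_p}$, the smallest slope of $\cV$ is less than $1$. Then it equals $1-1/h$, where $h$ is its multiplicity, and the corresponding subspace is conjugate to $V_J$ for a chain $J$ of height $h$.
\end{lem}

\pf Let $\nu\leq\mu$ be the dominant Newton cocharacter. The subspace in question is conjugate to the part $V'\subset V$ of largest $\nu$-weight, and this weight is positive. The character $\delta=\det V'$ is dominant, and $\langle\delta,\nu\rangle$ is an integer because the vertices of Newton polygons are integral. Thus
$$1\leq\langle\delta,\nu\rangle\leq\langle\delta,\mu\rangle\leq1 .$$
This gives the slope, and shows that $\mu$ has weights $(1,0,\dots,0)$ on $V'$. The centralizer of $\nu$ acts irreducibly on $V'$, with highest weight $\varpi$. A connected irreducible reductive subgroup of $GL(V')$ containing a cocharacter with these weights is all of $GL(V')$ \cite{Se}. So the simple roots of the centralizer which act non-trivially form a chain $J$, and $V'=V_J$. \eop

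We say that such a point has \emph{height $h$}. The other points of $\cS_{\F_p}$ have infinite height. The set $Z_h$ of points of height at least $h$ is closed, by Grothendieck's specialization theorem. Let $\cS^{\mathrm{fin}}$ be the complement in $\cS$ of the points of infinite height.

Every height from $1$ to $n$ occurs. Indeed, the image under $\iota$ of the basic class of slope $1/h$ lies in $B(G,\mu)$, and its Newton stratum is non-empty \cite{KMS}. The stratum $Z_h-Z_{h+1}$ is the locus in $Z_h$ where $(h,h-1)$ is a vertex of the Newton polygon, so it is affine over $\cS$ \cite{LV}.

Let $\Spf A$ be affine and \'etale over the $p$-adic completion of $\cS^{\mathrm{fin}}$. The rings $A_\bi$ are now defined, and each $A_\bi/p$ is regular with finite Frobenius.

\begin{lem}\label{H}
There is a formal group $H$ over $A$, natural in $A$, with Lie algebra $\gr^0\cV$ and with the following properties.
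\begin{enumerate}
\item The pair $(A,H)$ is versal, and its height strata are the $Z_h$.
\item Over $A_\bi[1/p]$, the Tate module $T$ of $H[p^\infty]_{A_\bi}$ is a saturated sub-local system of $\mathbb V$, naturally in $\bi$. At each geometric point it is conjugate under $G(\Z_p)$ to some $V_J$.
\end{enumerate}
\end{lem}

\pf We work over $A_\bi$. Let $h=\min\bi$, and let $I$ be the radical ideal of $Z_h$. Choose a lift $\sigma$ of Frobenius, and let $\varphi$ be the Frobenius of $\cV$. The operator $\varphi_h=p^{1-h}\Lambda^h\varphi$ on $\Lambda^h\cV$ is integral, and it has exactly one unit root at each point of $V(I)$.

Modulo $I$, its high powers have constant rank one. Their image is a line subbundle on which $\varphi_h$ is invertible, and $\varphi_h$ is nilpotent on the quotient. Consequently the iterates under $\varphi_h$ of any lift of this line converge $I$-adically to the unique stable lift. The line is decomposable modulo $I$, and we may start from a decomposable lift. So the limit is $\Lambda^hD$ for a subbundle $D\subset\cV$ of rank $h$. The second fundamental form of $\Lambda^hD$ commutes with $\varphi_h$, and $d\sigma$ is divisible by $p$, so it vanishes. Thus $D$ is horizontal.

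Modulo $p$, the operator $\varphi_h$ factors through $\gr^0\cV\otimes\Lambda^{h-1}\gr^1\cV$. As it is invertible on $\Lambda^hD$, the map $D\to\gr^0\cV$ is onto, and its kernel is a direct summand of $\gr^1\cV$. For the same reason $D$ is strongly divisible, with Hodge degrees $0$ and $1$.

By crystalline Dieudonn\'e theory \cite{La} and the Grothendieck--Messing theorem, $D$ is the covariant filtered Dieudonn\'e module of a $p$-divisible group $\cG_\bi$ over $A_\bi$. This group has height $h$ and Lie algebra $\gr^0\cV$, and it is connected. For $\bi\subset\bi'$, the uniqueness of $D$ identifies $\cG_{\bi'}$ with the identity component of the pull-back of $\cG_\bi$. So the formal groups of the $\cG_\bi$ are compatible.

The rings of functions on their infinitesimal neighbourhoods of zero are successive extensions of powers of $(\gr^0\cV)^{-1}$, which is defined over $A$. By Lemma \ref{cube}, the limits of these rings over $\bi$ are extensions of the same line bundles over $A$. They define $H$, which has the stated heights.

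By (S2) and \S\ref{setting}, the Kodaira--Spencer map identifies the tangent bundle with $\Hom(\gr^1\cV,\gr^0\cV)$. This surjects onto $\Hom(\gr^1D,\gr^0D)$. So at a closed point of height $h$ the classifying map to Lubin--Tate space is formally smooth, and (1) follows.

The relative comparison theorem \cite{Br,Kim} turns $D\subset\cV$ into an embedding $T_p\cG_\bi[1/p]\subset\mathbb V[1/p]$, natural in $\bi$. Every component of $\Spec A_\bi$ has a $W(k)$-point, with $k$ algebraically closed, which reduces into $V(I)$. There $[p](x)/x$ is Eisenstein, so $T_p\cG_\bi/p$ is irreducible. Hence $T_p\cG_\bi$ is homothetic to $\mathbb V\cap T_p\cG_\bi[1/p]$. We rescale the embedding by this locally constant power of $p$. It remains natural in $\bi$, because $T_p\cG_{\bi'}$ is saturated in $T_p\cG_\bi$.

At the same point, Lemma \ref{newton} and (S2) show that $T[1/p]$ is a $\mathbb Q_p$-point of the flag variety of conjugates of some $V_J$. The group $G(\Z_p)$ acts transitively on such points, which proves (2). \eop

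\subsection{Hecke correspondences}

Consider a geometric point of $\Spec A_\bi[1/p]$ and a finite subgroup $K$ of $\cG_\bi$ at that point. Let $T_K\supset T$ be the Tate module of $\cG_\bi/K$. Trivialize the $G(\Z_p)$-torsor so that $T=V_J$, and choose $\gamma\in GL_h(\mathbb Q_p)$ with $\gamma T=T_K$. Form the Hecke translate of our point by the coset $\iota(\gamma)G(\Z_p)$. Its lattice $\mathbb V_K=\iota(\gamma)V$ satisfies
\begin{equation}\label{sat}
\mathbb V_K\cap T[1/p]=T_K .
\end{equation}

If $K$ has order $p$, the coset lies in
$$G(\Z_p)\mu(p)^{-1}G(\Z_p)/G(\Z_p)=(G/P_\mu)(\F_p),$$
and it corresponds to the line $K\subset\mathbb V/p$. So it does not depend on any choice. In general the translate is the composite of translates of this kind along any complete flag in $K$. It is therefore independent both of the choices and of the flag. We obtain morphisms
$$\eta_r:\Spec O_r(A_\bi)[1/p]\longrightarrow\cS,$$
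natural in $\bi$. The map $\eta_1$ comes with an isogeny $\rho:s^*\mathcal A\to\eta_1^*\mathcal A$. Its kernel is killed by $p$, and it multiplies the polarization by $p$.

\begin{lem}\label{extend}
The morphism $\eta_1$ extends to $\Spec O_1(A_\bi)$. On the closed subscheme $\Spec A_\bi/p$ which classifies the kernel of Frobenius, the extension is Frobenius followed by the structure map to $\cS$.
\end{lem}

\pf By Lemma \ref{O1}(1), $O_1$ is regular, and $p$ does not lie in the $p$-th power of the maximal ideal of any of its local rings. By Vasiu and Zink \cite[Corollary 4]{VZ}, an abelian scheme over an open subset containing the generic fibre and all points of codimension one then extends over $O_1$. The abelian scheme $\eta_1^*\mathcal A$ extends in codimension one, since it is isogenous to $s^*\mathcal A$. So it extends over $O_1$. By normality, so do its polarization, its level structure and $\rho$. The resulting map to the Siegel scheme lifts to $\cS$ by (S1).

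The map $A_\bi/p\to A_{\bi\cup\{1\}}/p$ is injective. By naturality it is thus enough to prove the second assertion for $\bi=\{1\}$. There we can check it on $\overline\F_p$-points.

Lift such a point to $W(\overline\F_p)$. The line $T$ has Hodge--Tate weight $1$, so its stabilizer is the parabolic of the Hodge--Tate filtration. The corresponding step of the filtration on the Tate module of $\mathcal A$ is thus a Galois submodule of weight $1$, with quotient of weight $0$. Hence $\mathcal A$ is ordinary at this point, and $\ker\rho$ is the multiplicative part of $\mathcal A[p]$.

So $\rho$ reduces to the relative Frobenius, and the two points to be compared have the same image in the Siegel scheme. The isogeny $\rho$ respects the rational \'etale tensors, so its reduction respects the crystalline ones. The relative Frobenius carries the crystalline tensors to those of the Frobenius translate. The two points therefore agree by (S3). \eop

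\begin{lem}\label{hecke}
The pair $(A,H)$ has an isogeny structure, natural in $A$, for which the maps $t$ induce the maps $\eta_r$.
\end{lem}

\pf By Lemma \ref{extend} and formal \'etaleness, $\eta_1$ comes from a unique ring map $t:A_\bi\to O_1(A_\bi)$ which lifts Frobenius. Over $O_1[1/p]$ we have $t^*T\subset t^*\mathbb V=\mathbb V_K$.

We claim that $t^*T=T_K$. This can be checked at one point of each component. We choose a point with values in a finite extension of some $W(k)$, reducing into $Z_h$. There both $T[1/p]$ and $t^*T[1/p]$ are rational Tate modules of one-dimensional formal groups. They are therefore irreducible \cite{Se}, and they have $1$ among their Hodge--Tate weights. This weight has multiplicity one in $\mathbb V[1/p]$, so the two subspaces are equal. The claim follows from (\ref{sat}), as $t^*T$ is saturated.

Since $O_1$ is normal, Tate's theorem \cite[Theorem 4]{Ta} turns this equality into an isomorphism $s^*\cG_\bi/K\simeq t^*\cG_\bi$. This defines $f$ for $r=1$.

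By iteration we obtain a map $t:A_\bi\to O_{1,\dots,1}$ and an isomorphism $s^*\cG_\bi/K\simeq t^*\cG_\bi$, where $K$ is the top of the universal flag. The map $t$ is determined by $\eta_r$ and by the fact that it lifts the $r$-th power of Frobenius. The isomorphism is determined by the equality $t^*T=T_K$. So both descend to $O_r[1/p]$. By \S\ref{kos} we have $O_r=O_{1,\dots,1}\cap O_r[1/p]$, and so they descend to $O_r$. The first axiom of Definition \ref{iso} holds, because it holds on the generic fibre. All this is natural in $\bi$, and it glues over $A$ as in Lemma \ref{glue}.

By Lemma \ref{extend}, the second axiom holds for $t$. Over $A/p$ the isogeny $f$ is the relative Frobenius followed by an automorphism. The ring $A/p$ is regular and its generic points have height one, so this automorphism is $[u]$ for a locally constant $u\in\Z_p^\times$. Replace $f$ by $[u]^{-r}f$ on $O_r$. The first axiom is preserved, because $t(u)=s(u)$, and the second now holds. \eop

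\begin{lem}\label{ismild}
The triples $A_\bi$ are mild. If $G=GSpin(d,2)$ with $d\geq3$, and $V$ is the quadratic lattice, they are conformal.
\end{lem}

\pf The Kodaira--Spencer pairing $\kappa:\omega_{\mathcal A}\otimes\omega_{\mathcal A}\to\Omega_{A_\bi}$ is onto by (S1). The isogeny $\rho$ is horizontal and multiplies the polarization by $p$. So over $O_1[1/p]$ we have
$$\kappa(\rho^*a'\otimes\rho^*b')=p\cdot dt\,(\kappa(a'\otimes b'))\qquad\text{for }a',b'\in t^*\omega_{\mathcal A}.$$
As $\rho$ divides $p$, for any $a,b\in s^*\omega_{\mathcal A}$ we can solve $\rho^*a'=pa$ and $\rho^*b'=pb$. Then $p\,\kappa(a\otimes b)=dt(\kappa(a'\otimes b'))$. This is mildness.

In the orthogonal case, $\omega=(\gr^0\cV)^{-1}$ and $\Omega_{A_\bi}=\omega\otimes\gr^1\cV$. So $W=\gr^1\cV$, which has a perfect symmetric form. The isogeny $\rho$ induces a horizontal filtered isometry between $t^*\cV[1/p]$ and $s^*\cV[1/p]$.

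By construction, $f$ and $\rho$ induce the same map on $T[1/p]$, up to the unit $u$. By functoriality of the de Rham comparison, the isometry thus induces $e$ on $\omega$, up to $u$. Being horizontal, it induces $dt$ on $\omega\otimes\gr^1\cV$. Hence $\phi_1$ is, up to $u$, the isometry induced on $\gr^1\cV$. \eop

\subsection{Topological automorphic forms}

We can now state the main result.

\begin{thm}\label{main}
Let $\cS$ be as in \S\ref{setting}, and let $n$ be the largest height of a chain. Suppose that $p\geq n+2$, or that $G=GSpin(d,2)$ with $d\geq3$, $V$ is the quadratic lattice, and $p\geq5$. Then the \'etale site of $\cS^{\mathrm{fin}}$ carries a sheaf $\mathcal O^{\mathrm{top}}$ of commutative $S$-algebras with the following properties.
\begin{enumerate}
\item Its values on affine schemes are even periodic, with $\pi_{2k}\mathcal O^{\mathrm{top}}=\omega^{k}$, where $\omega$ is the automorphic line bundle $(\gr^0\cV)^{-1}$.
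\item The formal group of its $p$-completion is $H$. All heights from $1$ to $n$ occur.
\item Its $p$-completion is a sheaf of Adams algebras, whose power operations are those of Lemma \ref{hecke}. It is determined by these properties up to a contractible space of choices.
\item As the level away from $p$ varies, these sheaves are compatible and equivariant for $G(\mathbb A_f^p)$.
\end{enumerate}
\end{thm}

\pf Let $\Spec C$ be \'etale over $\cS^{\mathrm{fin}}$, and let $A$ be the $p$-completion of $C$. By Lemmas \ref{H}, \ref{hecke} and \ref{ismild}, $A$ is a rigid triple. It is natural in $C$, in the level, and for the action of $G(\mathbb A_f^p)$, since all the data used in its construction are. Theorem \ref{rigid} lifts this functor uniquely to a functor $C\mapsto\widehat R$ with values in Adams algebras.

It remains to glue in the generic fibre. The automorphism $[2]$ of $H$ is an automorphism of the triple. So it gives a natural automorphism of $\widehat R$, which acts by $2^k$ on $\pi_{2k}$.

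Consider the even rational spectra with an automorphism acting by $2^k$ on $\pi_{2k}$. These are complexes over the principal ideal domain $\mathbb Q[z^{\pm1}]$, and there are no $\Ext$ groups between different eigenvalues. Hence their mapping spaces are discrete, and $\pi_*$ is a symmetric monoidal equivalence onto the evenly graded vector spaces. The map of graded rings $\bigoplus_k\omega^k(C)[1/p]\to\pi_*\widehat R[1/p]$ therefore lifts functorially to a map of commutative $S$-algebras $R_{\mathbb Q}\to\widehat R[1/p]$.

Let $\mathcal O^{\mathrm{top}}(C)$ be the homotopy pull-back of $R_{\mathbb Q}\to\widehat R[1/p]\leftarrow\widehat R$. The exact sequence
$$0\longrightarrow C\longrightarrow C[1/p]\oplus A\longrightarrow A[1/p]\longrightarrow0$$
gives its homotopy groups. These are quasi-coherent, so $\mathcal O^{\mathrm{top}}$ satisfies \'etale descent. Its $p$-completion is $\widehat R$. \eop

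\begin{cor}\label{geom}
Under the same hypotheses, there is a geometric $\mathbf{S}$-stack for the standard \'etale topology of \cite{TV} whose truncation is $\cS^{\mathrm{fin}}$ and whose structure sheaf is the connective cover of $\mathcal O^{\mathrm{top}}$.
\end{cor}

\pf The scheme $\cS^{\mathrm{fin}}$ is quasi-compact and separated, so the nerve of a finite affine cover consists of affine schemes. The connective cover of $\mathcal O^{\mathrm{top}}$ carries \'etale maps of affine schemes to strongly \'etale maps. The construction of \cite[\S4.3]{TV} therefore applies without change. \eop

The global sections of $\mathcal O^{\mathrm{top}}$ form a commutative $S$-algebra of topological automorphic forms for $G$, with a descent spectral sequence starting from $H^i(\cS^{\mathrm{fin}},\omega^k)$. For $GSp_{2g}$ the bundle $\omega$ is the determinant of the Hodge bundle, so we obtain topological Siegel modular forms in every genus. For $GSpin(d,2)$ we obtain theories of arbitrarily large height at every prime $p\geq5$.

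Like the first construction of topological modular forms, ours does not say what the resulting object classifies. We therefore end with the analogue of the question which closes \cite{TV}. An answer might also give access to the small primes.

\begin{Q}\label{q}
Which functor on commutative $S$-algebras does $(\cS^{\mathrm{fin}},\mathcal O^{\mathrm{top}})$ represent?
\end{Q}

\end{document}
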